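# Polynomial Space Lower Bounds for Geometric Streams: MST, Facility Location, EMD, and the Exact Exponent for Diameter

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every constant-factor approximation of high-dimensional minimum spanning tree cost, facility location cost, or earth mover's distance requires polynomial space in one-pass dynamic streams. For fixed $c$, a $c$-approximation needs $n^{\Omega(1/c)}$ bits in $\ell_1$ and $n^{\Omega(1/c^2)}$ bits in $\ell_2$. For large constant $c$, the previous lower bounds were logarithmic.

We also determine the space complexity of $c$-approximating Euclidean diameter. It is $n^{\min\{1,\,2/(c^2-1)\}+o(1)}$ for every fixed $c>1$. Finally, in every normed space, the complexity of diameter is characterized by the dimension needed to embed the norm into $\ell_\infty$.

## 1. Introduction

### Model

A stream inserts and deletes points of the grid $[\Delta]^d=\{0,\dots,\Delta-1\}^d$. Multiplicities never become negative. A stream is *simple* if it inserts distinct points and then deletes some of them.

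An algorithm with $s\ge1$ bits of memory has a free random string. For each value of that string, it is a deterministic automaton with at most $2^s$ states. A *$c$-approximation* outputs, at the end of the stream, a number in $[\mathrm{OPT}/c,\mathrm{OPT}]$ with probability at least $2/3$.

We study the following objectives.

- **MST:** the cost of a minimum spanning tree.
- **Facility location:** $\min_F\big(f|F|+\sum_v\operatorname{dist}(v,F)\big)$, for a given opening cost $f$.
- **EMD:** the minimum cost of a perfect matching between equally many red and blue points.
- **Diameter**, minimum enclosing ball **radius**, and **furthest-neighbor** distance from a query given at the end.

### Previous results

Khanna, Padaki, Singal and Waingarten [KPSW25] proved an $n^{\Omega(1/c)}$ lower bound for diameter in a general metric. They highlighted two further problems.

The first is Krauthgamer's question about Euclidean diameter. Let $n$ be the number of distinct surviving points.

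- Indyk's algorithm [Ind03], adapted to deletions [KPSW25, PSW26], uses $\tilde O(n^{2/(c^2-1)})$ space.
- Padaki, Singal and Waingarten [PSW26] proved a lower bound of $n^{\Omega(1/(c^2\log c))}$, for algorithms that handle unbounded lengths and multiplicities.
- Giliberti and Hajiaghayi [GH26] obtained an exponent of the same order on linear-length streams with 0/1 multiplicities.
- Linear space was known to be necessary for $c<\sqrt2$ [AS15].

The second problem is that comparable lower bounds were missing for the other basic geometric objectives. Euclidean MST has a $c$-approximation in space $n^{\tilde O(1/\sqrt c)}$ [CCJLW23], and facility location has one in space $n^{O(1/c)}$ [CFJKVY22]. Those papers prove polynomial lower bounds only for ratios below $1.1035$ and $1.085$, respectively. For large constant $c$, the best lower bounds were of order $(\log n)/c$, for EMD [AIK08] and MST [CJLW22] in $\ell_1$. See also [PSW26, §1.2].

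### New results

**Theorem 1 (MST, facility location, EMD).** There are absolute constants $C,c_0>0$ such that the following holds for $p\in\{1,2\}$, all $c\ge1$ and all large $d$. Any $c$-approximation of MST, facility location or EMD in $(\{0,1\}^d,\ell_p)$, on streams of length at most $n=2^{Cd}$, uses
$$\Omega\big(2^{c_0d/c^p}/d^2\big)$$
bits. For fixed $c$ this is $n^{\Omega(1/c^p)}$.

Thus polylogarithmic space forces $c=\Omega((\log n/\log\log n)^{1/p})$. In $\ell_1$, the $\tilde O(\log n)$-approximation for MST of [CJLW22] is therefore optimal up to $\operatorname{poly}\log\log n$ factors.

**Theorem 2 (exact exponents).** Fix $c>1$ and $\varepsilon>0$. Consider Euclidean streams of length at most $2^{n^2}$ that end with at most $n$ distinct points. Put
$$\rho=\min\Big\{1,\frac{2}{c^2-1}\Big\}\ \text{ for diameter},\qquad \rho=\min\Big\{1,\frac{1}{c^2-1}\Big\}\ \text{ for radius and furthest neighbor}.$$
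For large $n$, every $c$-approximation uses at least $n^{\rho-\varepsilon}$ bits, even when $d=O(\log n)$ and $\Delta=O(1)$. Conversely, $O(n^{\rho+\varepsilon})$ bits suffice whenever $d,\log\Delta\le\operatorname{polylog}n$.

The upper bound is essentially Indyk's. The lower bound is new. Like those of [KPSW25, PSW26], it uses large multiplicities. The next theorem avoids them, at the price of rounding the exponent.

**Theorem 3 (simple streams).** Fix an integer $k\ge1$. Let $c<\sqrt{2k+1}$ for Euclidean diameter, or $c<\sqrt{k+1}$ for radius. Every $c$-approximation uses $\Omega(n^{1/k})$ bits, even on simple streams of length $n^{O(1)}$ that end with at most $n$ points.

So $\sqrt3$ is the exact threshold for sublinear-space diameter under deletions. For insertion-only streams the threshold is $\sqrt2$ [AS15].

Now let $X$ be any norm on $\mathbb R^d$, written in an Auerbach basis so that $\|x\|_\infty\le\|x\|_X\le\|x\|_1$. Let $N_X(c)$ be the least $N$ such that $X$ embeds linearly into $\ell_\infty^N$ with distortion at most $c$.

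**Theorem 4 (all norms).** Fix $1<c<c'$. Every $c$-approximation of diameter in $X$ uses $\Omega(N_X(c')/d^2)$ bits, even on simple streams with $\Delta=O(d^2)$. Conversely, on streams of length $M$ there is a $c'$-approximation using $N_X(c)\cdot\operatorname{poly}(d,\log\Delta,\log M)$ bits.

### Overview and notation

Section 2 converts a streaming algorithm into a homomorphism to a small finite abelian group. Section 3 shows that such a sketch cannot distinguish nearly pairwise independent objects from fully independent ones, which gives Theorem 1. Sections 4 and 5 show that $s^{t^2+o(1)}$ Gaussian points hide an outlier at $t$ times their radius, which gives Theorem 2. Section 6 proves Theorems 3 and 4 by an entropy argument about Minkowski sums.

We write $|x|$ for Euclidean length and $\mathrm{TV}$ for total variation distance. For $\theta\in\mathbb T=\mathbb R/\mathbb Z$, let $\|\theta\|$ be its distance to $0$ and let $e(\theta)=e^{2\pi i\theta}$. Characters are homomorphisms to $\mathbb T$, and $\hat\mu(\xi)=\sum_x\mu(x)e(\xi(x))$.

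## 2. From streams to finite groups

Reductions from streaming to linear sketching go back to [LNW14]. The Fourier-analytic approach is due to [HLY19], and polynomial-length streams were handled by [JLY26]. We give a self-contained proof of the form we need. The first lemma is the classical Wiener–Ditkin argument.

**Lemma 5.** There is an absolute constant $\eta\in(0,1/4)$ with the following property. Let $\mu$ be a finitely supported distribution on $\mathbb Z^U$ or on a finite abelian group, and let $y$ be a group element. Suppose $\|\xi(y)\|\le\eta$ for every character with $|\hat\mu(\xi)|>\eta/|\operatorname{supp}\mu|$. Then $\mathrm{TV}(\mu,\mu+y)\le0.01$.

*Proof.* Let $\psi:\mathbb T\to[0,1]$ equal $1$ on $[-\eta,\eta]$, vanish outside $[-2\eta,2\eta]$, and be linear in between. Write
$$(1-e(\theta))\psi(\theta)=\sum_jK_je(j\theta).$$
This function is $6\pi$-Lipschitz and supported on an interval of length $4\eta$. So $|K_0|=O(\eta^2)$, and Parseval gives $\sum j^2|K_j|^2=O(\eta)$. By Cauchy–Schwarz, $\sum|K_j|=O(\sqrt\eta)$.

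Let $\mu_j$ be the translate of $\mu$ by $jy$. The function $h=\mu_0-\mu_1-\sum_jK_j\mu_j$ has Fourier transform
$$\hat\mu(\xi)\,(1-e(\xi(y)))\,(1-\psi(\xi(y))).$$
This is at most $2\eta/|\operatorname{supp}\mu|$ in absolute value. By Fourier inversion, so is $h$. Summing over the support of $\mu_0-\mu_1$ gives $\|\mu_0-\mu_1\|_1\le4\eta+O(\sqrt\eta)$. Take $\eta$ small. ∎

**Lemma 6.** Let $U$ be finite, and let $\mathcal D_0,\mathcal D_1$ be distributions on vectors $y\in\mathbb Z_{\ge0}^U$ with $\|y\|_1\le D$. Suppose an $s$-bit algorithm outputs $b$ with probability at least $2/3$ on every stream of length at most $M$ whose final multiplicity vector lies in $\operatorname{supp}\mathcal D_b$. In each case below, there are a finite abelian group $G$ and a homomorphism $T:\mathbb Z^U\to G$ with $\mathrm{TV}(T\mathcal D_0,T\mathcal D_1)\ge0.3$. Here $C$ is an absolute constant.

- **(a)** If $M\ge(2s|U|D)^C$, we can take $\log|G|=O(s\log(2sD))$.
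- **(b)** If $M\ge(2^s|U|D)^C$, we can take $\log|G|=O(s)$.

*Proof.* Put $r=300s$ and $P=3^r$. In case (a), let $\alpha=1/2$ and $\beta=\eta/(4D)$. In case (b), let $\alpha=1/(2P)$ and $\beta=\eta/(4DP^3)$. Let $B=\lceil r/\beta^2\rceil$. Choose $L=\operatorname{poly}(|U|,1/\alpha,\log B)$ so that
$$e^{-L\alpha^2/2}\le\eta\,(LB+1)^{-|U|}.\tag{1}$$

*Step 1: fixing the memory states.* Let $\nu$ be the law of a vector in $\mathbb Z^U$ with independent $\mathrm{Bin}(B,1/2)$ coordinates. Insert independent blocks $X_1,\dots,X_L\sim\nu$, and put $X=\sum X_i$. Then apply the update $y-X$, one coordinate at a time and monotonically in each coordinate. The stream is legal and has length at most $2LB|U|+D\le M$.

Call the difference between the acceptance probabilities for $y\sim\mathcal D_1$ and $y\sim\mathcal D_0$ the *advantage*. Fix a random string with advantage at least $1/3$.

Condition on the memory states after each of the $L$ blocks. The blocks remain independent. Block $i$ now has law $\mu_i$, which is $\nu$ conditioned on an event of some probability $p_i$. Over the random states, $\mathbb E\ln(1/p_i)$ is a conditional entropy of a state, so it is at most $s$. By Markov's inequality, we can fix states for which the advantage is at least $1/3-0.01$ and
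$$\frac1L\sum_i\ln(1/p_i)\le100s.\tag{2}$$

Now $X$ has law $\mu=\mu_1*\dots*\mu_L$, and the output is a function of $y-X$. So the acceptance probability $a(y)$ satisfies
$$|a(y)-a(y')|\le\mathrm{TV}(\mu,\mu+y-y').\tag{3}$$

*Step 2: the large spectrum has few generators.* This step follows the standard proof of Chang's lemma [Cha02]. For $\xi\in\mathbb T^U$, define $\delta(\xi)\ge0$ by
$$\delta(\xi)^2=\frac1L\sum_i\big(1-|\hat\mu_i(\xi)|^2\big)=\frac1{2L}\sum_i\mathbb E\,\big|e(\xi\cdot(X_i-X_i'))-1\big|^2,$$
where $X_i'$ is an independent copy of $X_i$. The second formula shows that $\delta$ is subadditive. The first gives $|\hat\mu(\xi)|\le e^{-L\delta(\xi)^2/2}$. Let $\Gamma_u=\{\xi:\delta(\xi)\le u\}$.

Distances in $\mathbb T^U$ are measured in $\ell_\infty$. Call a set *dissociated* if each of its nontrivial $\{-1,0,1\}$-combinations is at distance more than $\beta$ from $0$. Such a combination $\zeta$ has $|\hat\nu(\zeta)|\le\cos(\pi\beta)^B\le3^{-r}$.

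Suppose $\Lambda\subseteq\Gamma_{1/2}$ is dissociated and $|\Lambda|=r$. Fix $i$, and put $z_\xi=\overline{\hat\mu_i(\xi)}$ and $W=\sum_{\xi\in\Lambda}|z_\xi|^2$. We use the inequality $e^{ux}\le e^{u^2/2}(1+x\tanh u)$ for $|x|\le1$. For suitable $|b_\xi|\le1$, it gives
$$\mathbb E_{x\sim\nu}\exp\Big(\sum_{\xi\in\Lambda}\operatorname{Re}z_\xi e(\xi\cdot x)\Big)\le e^{W/2}\,\mathbb E_{x\sim\nu}\prod_{\xi\in\Lambda}\big(1+\operatorname{Re}b_\xi e(\xi\cdot x)\big)\le2e^{W/2}.$$
The last step expands the product into $3^r$ characters. By Jensen's inequality under $\mu_i$, the left side is at least $p_ie^W$. Hence $W\le2\ln(2/p_i)$. Averaging over $i$ and using (2) gives $\frac34r\le200s+2$, which is false.

So a maximal dissociated set $\Lambda\subseteq\Gamma_{1/2}$ has fewer than $r$ elements. By maximality, every element of $\Gamma_{1/2}$ is within $\beta$ of a $\{-1,0,1\}$-combination of $\Lambda$. In particular:

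> (∗) Among any $P+1$ elements of $\Gamma_{1/2}$, two are within distance $2\beta$.

*Step 3: rounding to a finite group.* We find a small finite subgroup $\Xi\le\mathbb T^U$ such that every element of $\Gamma_\alpha$ is within $2\beta$ of $\Xi$.

In case (a), round the coordinates of the elements of $\Lambda$ to multiples of $1/\lceil r/\beta\rceil$. The rounded vectors generate a suitable $\Xi$, of order at most $\lceil r/\beta\rceil^r$.

In case (b), take $\xi\in\Gamma_\alpha$ and apply (∗) to $0,\xi,\dots,P\xi$. It follows that $\xi$ is within $2\beta$ of an element $\xi^*$ of order at most $P$. Let $\Xi$ be generated by all the $\xi^*$. We claim that $|\Xi|\le P$.

If not, adding generators one at a time produces a subgroup whose order lies in $(P,P^2]$. Its elements are pairwise at least $P^{-2}$ apart. By breadth-first search, at least $P+1$ of them are sums of at most $P$ generators. Replace each $\xi^*$ by $\xi$ in these sums. This gives $P+1$ elements of $\Gamma_{1/2}$ at pairwise distance at least $P^{-2}-4P\beta>2\beta$, contradicting (∗).

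*Step 4: the sketch.* Let $G$ be the dual group of $\Xi$, and let $T(y)$ be the character $\xi\mapsto\xi\cdot y$. Suppose $Ty=Ty'$ and $\|y\|_1,\|y'\|_1\le D$. Then $\|\xi\cdot(y-y')\|\le4\beta D\le\eta$ for all $\xi\in\Gamma_\alpha$. By (1), (3) and Lemma 5, $|a(y)-a(y')|\le0.01$.

So $a(y)$ is within $0.01$ of a $[0,1]$-valued function of $Ty$. Therefore $\mathrm{TV}(T\mathcal D_0,T\mathcal D_1)\ge1/3-0.03\ge0.3$. ∎

## 3. MST, facility location and EMD

### 3.1 An indistinguishability lemma

Let $V$ be a finite set with the uniform measure. Call a random tuple $(a_1,\dots,a_w)\in V^w$ *$\lambda$-pairwise independent* if each $a_j$ is uniform and
$$|\operatorname{Cov}(f(a_i),g(a_j))|\le\lambda\|f\|_2\|g\|_2\quad\text{for all }i\ne j\text{ and }f,g:V\to\mathbb R.$$

**Lemma 7.** Let $G$ be an abelian group with $|G|\le2^\ell$, where $\ell\ge1$, and let $\tau_1,\dots,\tau_w:V\to G$. Let $Y=\sum_j\tau_j(a_j)$ for a $\lambda$-pairwise independent tuple. Let $Y'$ be the same sum for independent uniform $a_j$. Using independent copies throughout, define:

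- $\Sigma$, the sum of $m$ copies of $Y'$ and $wm$ copies of $Y$;
- $\Sigma'$, the sum of $(w+1)m$ copies of $Y'$.

Then
$$\mathrm{TV}(\Sigma,\Sigma')\le0.04+O\big(w^4\ell^6(\lambda+m^{-1/2})\big).$$

*Proof.* The $m$ common copies of $Y'$ will turn any test into a smooth function of at most $\ell$ real variables. We then apply Lindeberg's replacement method.

*Step 1: real coordinates.* Let $\mu$ be the law of the sum of $m$ copies of $Y'$, and let $\Gamma=\{\xi:|\hat\mu(\xi)|>\eta/|G|\}$. Choose a maximal set $\xi_1,\dots,\xi_r\in\Gamma$ whose subset sums are distinct. Then $r\le\ell$, and every element of $\Gamma$ is a $\{-1,0,1\}$-combination of the $\xi_i$. Put $\pi=(\xi_1,\dots,\xi_r):G\to\mathbb T^r$.

We have $|\hat\mu(\xi)|=\prod_j|\mathbb E_a\,e(\xi(\tau_j(a)))|^m$. Also $1-\cos2\pi\theta\ge8\|\theta\|^2$. So for $\xi\in\Gamma$ and independent uniform $a,a'$,
$$8\,\mathbb E\,\|\xi(\tau_j(a)-\tau_j(a'))\|^2\le1-|\mathbb E\,e(\xi(\tau_j(a)))|^2\le\frac2m\ln\frac{|G|}\eta.$$

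Sum this over $\xi_1,\dots,\xi_r$. For each $j$, fix a value of $a'$ that does at least as well as the average, and subtract the constant $\tau_j(a')$ from $\tau_j$. This translates $\Sigma$ and $\Sigma'$ equally and does not change $\Gamma$. Now let $z_j(a)\in[-\frac12,\frac12)^r$ represent $\pi(\tau_j(a))$. Then
$$|z_j|^2\le\ell,\qquad\mathbb E|z_j|^2\le v:=O(\ell^2/m).\tag{4}$$

*Step 2: smoothing a test.* Fix $E\subseteq G$ and let $f(g)=\mu(E-g)$. Suppose $\pi(g)$ and $\pi(g')$ are within $\eta$ in the $\ell_1$ metric of $\mathbb T^r$. Then $\|\xi(g-g')\|\le\eta$ for all $\xi\in\Gamma$, so Lemma 5 gives $|f(g)-f(g')|\le0.01$.

Define a periodic function $F_0:\mathbb R^r\to[0,1]$ by $F_0(x)=f(g)$, where $\pi(g)$ is nearest to $x\bmod1$ in that metric. Let
$$F(x)=\mathbb E\,F_0(x+\sigma Z),\qquad Z\sim\mathcal N(0,I_r),\quad\sigma=\frac{\eta}{200\ell}.$$
By Markov's inequality, $\|\sigma Z\|_1\le\eta/2$ with probability at least $0.99$. Hence
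$$|F(\pi(g))-f(g)|\le0.02\quad\text{for all }g\in G.\tag{5}$$
Differentiating the Gaussian density gives $\|D^2F\|=O(\ell^2)$ and $\|D^3F\|=O(\ell^3)$, as multilinear forms on Euclidean space.

*Step 3: replacement.* By (5), at a cost of $0.04$ it suffices to compare the expectations of $F\circ\pi$ on a sum of $wm$ copies of $Y$ and on a sum of $wm$ copies of $Y'$. Replace one copy at a time and condition on the others. We must then compare $\mathbb E\,h(z_1+\dots+z_w)$ under the two laws of the tuple, where $h$ is a translate of $F$ and $z_j=z_j(a_j)$.

For any $x,y$,
$$\begin{aligned}h(x+y)-h(x)-h(y)+h(0)&=\int_0^1\!\!\int_0^1D^2h(ux+u'y)[x,y]\,du\,du'\\&=D^2h(0)[x,y]+O\big(\ell^3|x||y|(|x|+|y|)\big).\end{aligned}$$
Apply this with $x=z_1+\dots+z_{j-1}$ and $y=z_j$, and sum over $j$:
$$h\Big(\sum_jz_j\Big)=h(0)+\sum_j\big(h(z_j)-h(0)\big)+\sum_{i<j}D^2h(0)[z_i,z_j]+O\Big(w\ell^3\sum_{i\ne j}|z_i|^2|z_j|\Big).$$

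We compare expectations term by term.

- The terms involving a single $z_j$ have the same expectation under both laws.
- Each bilinear term changes by $O(\ell^2\lambda v)$. To see this, apply the covariance bound to each coordinate of $z_i$ and of $D^2h(0)z_j$, then use Cauchy–Schwarz.
- Under either law, (4) and the covariance bound give $\mathbb E|z_i|^2|z_j|\le v^{3/2}+\lambda\sqrt\ell\,v$ for $i\neq j$.

One replacement therefore costs $O(w^3\ell^6(\lambda+m^{-1/2})/m)$. There are $wm$ replacements. ∎

### 3.2 Proof of Theorem 1

We need objects that are geometrically close but nearly pairwise independent. Cosets of a code provide them. This quotient of the cube was used for nonembeddability by Khot and Naor [KN06], and for the logarithmic bound in [AIK08].

We may assume that $d$ is even, $c\le d$ and $s\le2^d$. Let $H$ denote binary entropy. Since $H(1/10)<1/2$, a random linear code shows that there is $\mathcal C\le\mathbb F_2^d$ of dimension $d/2$ such that both $\mathcal C$ and $\mathcal C^\perp$ have minimum distance at least $d/10$. Set
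$$V=\mathbb F_2^d/\mathcal C,\quad\theta=\frac1{20000c},\quad w=2\lceil1/\theta\rceil,\quad m=\lfloor2^{d/20}\rfloor,\quad R=d^{1/p}.$$
Thus $R$ is the diameter of the cube. We also take $R$ as the facility opening cost.

A *planted tuple* is $a_j=x+\zeta_j+\mathcal C$ for $j=1,\dots,w$. Here $x$ is uniform in $\mathbb F_2^d$, and all bits of the $\zeta_j$ are independent $\mathrm{Bernoulli}(\theta^p)$. The characters of $V$ are indexed by $\mathcal C^\perp$, so for $i\ne j$,
$$\operatorname{Cov}(f(a_i),g(a_j))=\sum_{0\ne\chi\in\mathcal C^\perp}\hat f(\chi)\hat g(\chi)(1-2\theta^p)^{2\,\mathrm{wt}(\chi)}.$$
The tuple is therefore $\lambda$-pairwise independent with $\lambda=e^{-2\theta^pd/5}$.

A tuple contributes all points of its $w$ cosets to the input. For EMD, the points of $a_j$ are red when $j$ is odd and blue when $j$ is even. We use two input distributions:

- $\mathcal D_0$ has $m$ fully independent tuples and $wm$ planted tuples;
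- $\mathcal D_1$ has $(w+1)m$ fully independent tuples.

Both have $n_0=(w+1)wm\,2^{d/2}\le2^d$ points, counted with multiplicity.

*The cost under $\mathcal D_1$ is large.* Two independent cosets are within Hamming distance $d/20$ with probability at most $2^{(H(1/20)-1/2)d}\le2^{-d/5}$. There are $O(d^42^{d/10})$ pairs of cosets. Points of the same coset are at Hamming distance at least $d/10$. So with probability $1-o(1)$, all input points are at least $R/20$ apart.

All three objectives are then at least $n_0R/40$. For facility location, this holds because a facility has at most one client at distance less than $R/40$.

*The cost under $\mathcal D_0$ is small.* A planted tuple splits into *stars* $\{x+u+\zeta_j\}_{j\le w}$ with centers $x+u$, one for each $u\in\mathcal C$. Each star is half red and half blue. There are $n_0/(w+1)$ stars and $n_0/(w+1)$ points outside stars. These two numbers sum to at most $\theta n_0$.

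Let $S$ be the total distance from star points to their centers. By Jensen's inequality, $\mathbb ES\le\theta n_0R$. Each objective is at most $2S+\theta n_0R$:

- for MST, take a path through each star and connect the resulting components arbitrarily;
- for facility location, open a facility at each center and at each point outside the stars;
- for EMD, match within each star and match the remaining points arbitrarily.

By Markov's inequality, with probability at least $0.99$ each objective is at most $300\theta n_0R<n_0R/(40c)$.

*Conclusion.* A $c$-approximation distinguishes the two distributions conditioned on these events. Lemma 6(a) applies with stream length $2^{O(d)}$. It gives a homomorphism $T$ with $\log_2|G|\le\ell=O(sd)$. After removing the conditioning, $\mathrm{TV}(T\mathcal D_0,T\mathcal D_1)\ge0.28$.

Let $\tau_j(a)$ be the image under $T$ of the indicator vector of the coset $a$, with the appropriate color in the case of EMD. Lemma 7 gives
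$$w^4\ell^6(\lambda+m^{-1/2})=\Omega(1).$$
Since $w=O(d)$ and $\lambda+m^{-1/2}=O(2^{-\Omega(d/c^p)})$, the theorem follows. ∎

## 4. The hard Euclidean instance

Theorems 2 and 3 use the same geometry: two opposite outliers, each hidden by its own cluster. We work on a torus so that the construction is exactly translation invariant.

For an integer $R$, let $\mathbb X=(\mathbb R/2\pi R\mathbb Z)^d$. Define
$$\iota_0(x)=\big(R\cos(x_i/R),\,R\sin(x_i/R)\big)_{i\le d}\in\mathbb R^{2d}.$$
Let $\iota(x)$ be $\iota_0(x)$ with each coordinate rounded to the nearest multiple of $1/R$. Up to scaling and translation, $\iota$ takes values in the grid $U=[2R^2+1]^{2d}$. We have $|\iota(x)-\iota_0(x)|\le\sqrt d/R$ and
$$|\iota_0(x+y)-\iota_0(x)|^2=\sum_i4R^2\sin^2\frac{y_i}{2R}\le|y|^2.\tag{6}$$

A *cloud* is a random list of at most $n/3$ vectors in $\mathbb R^d$ with two properties. Each vector has law $\mathcal N(0,I)$, and each pairwise difference has law $\mathcal N(0,\sigma^2I)$ for some $\sigma^2\le2$.

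Independently draw a uniform $o\in\mathbb X$, a vector $Z\sim\mathcal N(0,I)$, and clouds $A^+,A^-$. For $a>0$ and $t\ge1$, define
$$Q^\pm=\iota(o\pm aZ+A^\pm),\qquad Q=Q^+\cup Q^-,\qquad u^\pm=\iota\big(o\pm(a+t)Z\big).$$
Each cluster center $o\pm aZ$ is uniform and independent of $(Z,A^\pm)$.

**Lemma 8.** Fix $t\ge1$ and $c$. In each case below, there are constants $a,R,K$ and a threshold $b=b(n)$ such that, for $d=\lceil K\ln n\rceil$, with probability $1-o(1)$ we have $u^\pm\notin Q$ and the stated gap.

1. If $c<\sqrt{2t^2+1}$, then $\operatorname{diam}Q\le b$ and $|u^+-u^-|>cb$.
2. If $c<\sqrt{t^2+1}$, then $Q$ lies within distance $b$ of $\iota(o)$, and $|u^+-u^-|>2cb$.

*Proof.* Fix $a>0$ and a small $\epsilon>0$. Before $\iota$ is applied, the difference of two cluster points is Gaussian with coordinate variance at most $4a^2+2$. The difference between a cluster point and $o$ has coordinate variance $a^2+1$. Take $K$ and $R$ large. By (6), the $\chi^2$ tail bound and a union bound, with probability $1-o(1)$,
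$$\operatorname{diam}Q\le(1+\epsilon)\sqrt{(4a^2+2)d},\qquad\max_{v\in Q}|v-\iota(o)|\le(1+\epsilon)\sqrt{(a^2+1)d}.$$

For fixed $h$, we have $\mathbb E\,4R^2\sin^2(hZ_1/2R)\to h^2$ as $R\to\infty$. So for large $R$, (6) and the law of large numbers give, with probability $1-o(1)$,
$$|u^+-u^-|\ge2(1-\epsilon)(a+t)\sqrt d,\qquad|u^\pm-\iota(o)|\ge(1-\epsilon)(a+t)\sqrt d.$$
Since $a+t>\sqrt{a^2+1}$, the outliers are not in $Q$.

For case 1, take $a=1/(2t)$, so that $4(a+t)^2/(4a^2+2)=2t^2+1$. For case 2, take $a=1/t$, so that $(a+t)^2/(a^2+1)=t^2+1$. ∎

## 5. The exact exponent

### 5.1 How many Gaussian points hide an outlier

**Lemma 9.** Let $G$ be an abelian group with $|G|\le2^\ell$, where $\ell\ge1$, and let $\tau:\mathbb X\to G$ be measurable. Let $t\ge1$ and $0<\delta<1$. Put
$$\kappa=\sqrt{2\ln(2\ell/\delta)},\qquad\lambda^*=e^{(t\kappa+1)^2/2},$$
and let $m\ge\lambda^*\ln(\ell/\delta)$. Independently draw a uniform $q\in\mathbb X$ and $Z,Z_1,\dots,Z_m\sim\mathcal N(0,I)$. Then with probability at least $1-(t+1)\delta$,
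$$\tau(q+tZ)\in\big\langle\tau(q+Z_1),\dots,\tau(q+Z_m)\big\rangle.$$

The idea is to give each $g\in G$ a level, which measures how many Gaussian samples around a center $x$ are needed to generate $g$. At each $x$ there are at most $\ell$ distinct levels. As $x$ moves in a random direction, a maximum of only $\ell$ Gaussians therefore controls all the levels at once.

The levels come from the density decomposition of a polymatroid [Fuj80]. The interpolation is in the style of Maurey and Pisier [Pis86], and the sampling step is in the style of Karger [Kar98].

*Proof.* Let $\gamma_x$ be the law of $\tau(x+Z)$. All the $\gamma_x$ have the same support. After changing $\tau$ on a null set and shrinking $G$, we may assume this support generates $G$. We may also assume $G\neq0$.

*Step 1: levels.* For $\lambda>0$, give each subgroup $H\le G$ the cost $\log_2|H|-\lambda\gamma_x(H)$.

Suppose $\lambda\gamma_x\le\lambda'\gamma_{x'}$ pointwise, and let $F,F'$ minimize the respective costs. Comparing $F$ with $F\cap F'$ gives
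$$\log_2\frac{|F+F'|}{|F'|}=\log_2\frac{|F|}{|F\cap F'|}\le\lambda\gamma_x(F\setminus F')\le\lambda'\gamma_{x'}\big((F+F')\setminus F'\big).$$
So $F+F'$ also minimizes the second cost. Consequently there is a largest minimizer $F_x(\lambda)$, and
$$\lambda\gamma_x\le\lambda'\gamma_{x'}\quad\Longrightarrow\quad F_x(\lambda)\subseteq F_{x'}(\lambda').\tag{7}$$

We have $F_x(\lambda)=0$ for $\lambda<1$, and $F_x(\lambda)=G$ for large $\lambda$. As $\lambda$ grows, $F_x(\lambda)$ runs through a chain
$$0=H_0<H_1<\dots<H_k=G,\qquad k\le\ell,$$
which we call the *chain at $x$*.

For $g\ne0$, define its level $\lambda_x(g)=\inf\{\lambda:g\in F_x(\lambda)\}\ge1$. By continuity, $H_{i-1}$ and $H_i$ have equal cost at the value of $\lambda$ where one gives way to the other. Hence
$$\lambda_x(g)=\frac{\log_2|H_i/H_{i-1}|}{\gamma_x(H_i\setminus H_{i-1})}\quad\text{for }g\in H_i\setminus H_{i-1}.\tag{8}$$
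Summing over the chain gives
$$\sum_{g\ne0}\gamma_x(g)\lambda_x(g)\le\ell.\tag{9}$$

*Step 2: gradients.* Put $\phi_g(x)=\sqrt{2\ln(2\lambda_x(g))}$. For each $h$ in the common support, $\ln\gamma_x(h)$ is smooth on the compact torus. By (7), each $\phi_g$ is therefore Lipschitz.

For subgroups $H<H'$ such that $H'\setminus H$ meets the support, define the smooth function
$$\phi_{H,H'}(x)=\sqrt{2\ln\frac{2\log_2|H'/H|}{\gamma_x(H'\setminus H)}}.$$
We claim that $|\nabla\phi_{H,H'}|\le1$. Put $S=H'\setminus H$ and
$$w=\nabla\ln\gamma_x(S)=\mathbb E[Z\mid\tau(x+Z)\in S].$$
Jensen's inequality gives $\gamma_x(S)e^{|w|^2}\le\mathbb Ee^{\langle w,Z\rangle}=e^{|w|^2/2}$. Since $\log_2|H'/H|\ge1$, it follows that
$$|w|\le\sqrt{2\ln(1/\gamma_x(S))}\le\phi_{H,H'}(x).$$
The claim follows because $|\nabla\phi_{H,H'}|=|w|/\phi_{H,H'}$.

*Step 3: moving the center.* Using the chain at $x$, define
$$W(x,z)=\max_i\big|\langle\nabla\phi_{H_{i-1},H_i}(x),z\rangle\big|.$$
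By (8), $\phi_g(x)$ equals one of the values $\phi_{H_{i-1},H_i}(x)$. Two Lipschitz functions on an interval have equal derivatives almost everywhere on the set where they agree, and there are only finitely many pairs of subgroups. So for every $q$, $Z$ and $g\ne0$,
$$\Big|\frac d{d\sigma}\phi_g(q+\sigma Z)\Big|\le W(q+\sigma Z,Z)\quad\text{for almost every }\sigma.$$

For fixed $\sigma$, the point $q+\sigma Z$ is uniform and independent of $Z$. Given this point, $W$ is the largest absolute value of at most $\ell$ centered Gaussians, each of variance at most $1$. Thus
$$\mathbb E\,(W(q+\sigma Z,Z)-\kappa)_+\le\ell e^{-\kappa^2/2}\le\delta.$$
Put $q'=q+(t-1)Z$. Integrate over $\sigma\in[0,t-1]$ and apply Markov's inequality. With probability at least $1-(t-1)\delta$,
$$\phi_g(q)\le\phi_g(q')+(t-1)\kappa+1\quad\text{for all }g\ne0\text{ simultaneously}.\tag{10}$$

Now take $g=\tau(q+tZ)=\tau(q'+Z)$. Given $q'$, it has law $\gamma_{q'}$. By (9) and Markov's inequality, with probability at least $1-\delta$ either $g=0$ or $\phi_g(q')\le\kappa$. In the latter case, (10) gives $\lambda_q(g)<\lambda^*$. In both cases $g\in F:=F_q(\lambda^*)$.

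*Step 4: the samples generate $F$.* Condition on $q$ and reveal the samples $\tau(q+Z_i)$ one at a time. Let $H$ be generated by the revealed samples that lie in $F$. Since $F$ minimizes the cost,
$$\gamma_q(F\setminus H)\ge\frac{\log_2|F/H|}{\lambda^*}.$$
A sample in $F\setminus H$ decreases $\log_2|F/H|$ by at least $1$. After $m$ samples,
$$\Pr[H\ne F]\le\mathbb E\log_2|F/H|\le\ell(1-1/\lambda^*)^m\le\delta.$$
The three failure probabilities sum to at most $(t+1)\delta$. ∎

### 5.2 The lower bound in Theorem 2

We first treat diameter and radius. Suppose $s\le n^{\rho-\varepsilon}$, where $0<\varepsilon<\rho$. Choose $t$ with $1/\rho<t^2<1/(\rho-\varepsilon)$. Then $t>1$, and the relevant case of Lemma 8 applies.

Use clouds of $\lfloor n/3\rfloor$ independent Gaussians. Let $y_0$ give each point of $Q$ an independent uniform multiplicity in $\{1,\dots,2^n\}$. Let
$$y_1=y_0+\mathbf 1_{u^+}+\mathbf 1_{u^-}.$$
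Conditioned on the event of Lemma 8, the algorithm distinguishes $y_0$ from $y_1$. Lemma 6(b) applies with stream length $2^{O(n)}$. It gives a homomorphism $T$ with $\log_2|G|\le\ell=O(n^{\rho-\varepsilon})$ and
$$\mathrm{TV}(Ty_0,Ty_1)\ge0.3-o(1).$$

Apply Lemma 9 to each cluster, with $\tau(x)=T(\mathbf 1_{\iota(x)})$ and $\delta=1/\ln n$. It requires $n^{t^2(\rho-\varepsilon)+o(1)}=o(n)$ samples. So with probability $1-o(1)$, both $T(\mathbf 1_{u^+})$ and $T(\mathbf 1_{u^-})$ lie in
$$H=\langle T(\mathbf 1_v):v\in Q\rangle.$$

Condition on the points. Each term $y_0(v)T(\mathbf 1_v)$ is within total variation $|G|2^{-n}$ of uniform on the cyclic group $\langle T(\mathbf 1_v)\rangle$. So $Ty_0$ is within $n|G|2^{-n}=o(1)$ of uniform on $H$. Adding an element of $H$ preserves this uniform law. Hence $\mathrm{TV}(Ty_0,Ty_1)=o(1)$, a contradiction.

For furthest neighbor, take the median of $O(\log|U|)=O(\log n)$ independent copies, so that all queries in $U$ are answered correctly with probability at least $2/3$. The smallest answer over all queries separates the two cases of Lemma 8(2). The same argument then applies, and the logarithmic factor is absorbed into $\varepsilon$. ∎

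### 5.3 The upper bound in Theorem 2

We include the random projection argument of [Ind03] for completeness.

*A one-dimensional sketch.* Suppose the surviving points have projections of width $w$ on a fixed line. For constant $\epsilon>0$, we can find their minimum and maximum within additive error $2\epsilon\max\{w,1\}$, as follows.

For each scale $h=1,2,4,\dots$, cut the line into intervals of length $\epsilon h$. Keep a standard $(\lceil1/\epsilon\rceil+2)$-sparse recovery sketch of the interval counts, with a fingerprint to detect failure. Recovery succeeds when $h\ge w$. Use the smallest successful scale.

All arithmetic can be done modulo a random prime with $\operatorname{polylog}n$ bits. With high probability, the prime divides none of the $\operatorname{poly}(n)$ nonzero final counts, each of which is at most $2^{n^2}$. So this sketch takes $\operatorname{polylog}n$ bits and has error probability $1/\operatorname{poly}(n)$.

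In the same way, $n$-sparse recovery stores the whole point set in $\tilde O(n)$ bits, which handles $\rho=1$. A $1$-sparse sketch detects inputs with at most one point.

*Projections.* Let $j=2$ for diameter and $j=1$ for the other two problems. Fix $\theta>j/(c^2-1)$. Draw $\lceil n^\theta\rceil$ standard Gaussian vectors $g_i$, and put
$$|x|_*=\max_i\frac{|\langle g_i,x\rangle|}{\sqrt{2\ln n}}.$$
For small fixed $\epsilon$, the following hold with probability $1-o(1)$.

- For all $x$, we have $|x|_*\ge(\sqrt\theta-\epsilon)|x|$. Indeed, a fixed unit vector has $|x|_*<\sqrt\theta-\epsilon/2$ with probability $\exp(-n^{\Omega(1)})$. Take a union bound over a $1/n$-net of the sphere, and use $\max_i|g_i|\le\operatorname{polylog}n$.
- For any $n^j$ vectors fixed in advance, we have $|x|_*\le(\sqrt{\theta+j}+\epsilon)|x|$. This follows from Gaussian tails and a union bound.

Apply the second bound to the pairwise differences for diameter. For radius and furthest neighbor, apply it to the differences from the optimal center or from the query. The objective measured in $|\cdot|_*$ then determines the Euclidean objective within a factor arbitrarily close to $\sqrt{1+j/\theta}<c$.

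The objective in $|\cdot|_*$ depends only on the minimum and maximum of each projection. It is at least half the largest projected width divided by $\sqrt{2\ln n}$, and that width is at least $1$. So the one-dimensional sketches compute it within a factor $1+O(\epsilon)$, using $\tilde O(n^\theta)$ bits in total. ∎

## 6. Simple streams and arbitrary norms

### 6.1 An information function

The function below comes from the theory of index coding [BKL13] and was used for diameter in [GH26].

Fix an $s$-bit $c$-approximation for diameter or radius over a finite universe $U$. Let $\omega$ be its random string. Draw independent uniform bits $(x_v)_{v\in U}$, insert the points with $x_v=1$, and let $\mathsf M$ be the resulting state. Using Shannon entropy, define
$$J(S)=H(\mathsf M\mid x_{U\setminus S},\omega),\qquad J(A\mid B)=J(A\cup B)-J(B).$$
Then $0\le J\le s$. For disjoint $A$ and $B$, independence of the bits gives
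$$J(A\mid B)=I\big(x_A\,;\,\mathsf M,x_{U\setminus(A\cup B)},\omega\big).\tag{11}$$
This quantity is nonnegative and decreases as $B$ grows. So $J$ is monotone and submodular. In particular, for all $A,B,C$,
$$J(A\mid C)\le J(A\mid B)+J(B\mid C).\tag{12}$$

**Lemma 10.** Let $O,Q\subseteq U$ be disjoint, with $|O|=2$. Suppose the objective on $O$ is more than $c$ times the objective on $Q$. Suppose also that the algorithm is correct on simple streams that end inside $O\cup Q$. Then $J(O\mid Q)\ge c_1$ for an absolute constant $c_1>0$.

*Proof.* Given $\mathsf M$, $\omega$ and $x_{U\setminus(O\cup Q)}$, delete all inserted points outside $O\cup Q$. Test whether the output exceeds the objective on $Q$. Both objectives are monotone under inclusion. So the test accepts with probability at least $2/3$ when $x_O=11$, and at most $1/3$ when $x_O=00$. It therefore carries $\Omega(1)$ information about $x_O$. Now use (11). ∎

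### 6.2 Minkowski sums hide outliers

Let $\mathbb X$ be a $d$-dimensional torus, and let $\iota:\mathbb X\to U$ be measurable.

**Lemma 11.** Let $S_1,\dots,S_k$ be lists of $m$ vectors each. Suppose these vectors, and one more vector $z$, are drawn independently from the same distribution on $\mathbb R^d$. Let $q\in\mathbb X$ be uniform and independent of them. Then
$$\mathbb E\,J\big(\{\iota(q+kz)\}\ \big|\ \iota(q+S_1+\dots+S_k)\big)\le\frac{ks}{m+1}.$$

*Proof.* For $0\le j\le k$, put $B_j=\iota(q+(k-j)z+S_1+\dots+S_j)$. By (12), it suffices to show that $\mathbb EJ(B_{j-1}\mid B_j)\le s/(m+1)$ for each $j\ge1$.

Write $z_0=z$ and $S_j=(z_1,\dots,z_m)$. The point $q+(k-j)z$ is uniform and independent of all the vectors. Hence the sets
$$E_i=\iota\big(q+(k-j)z+S_1+\dots+S_{j-1}+z_i\big),\qquad0\le i\le m,$$
are exchangeable. We have $B_{j-1}=E_0$ and $B_j=E_1\cup\dots\cup E_m$. By submodularity,
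$$\sum_{i=0}^mJ\Big(E_i\ \Big|\bigcup_{h\ne i}E_h\Big)\le\sum_{i=0}^mJ\Big(E_i\ \Big|\bigcup_{h<i}E_h\Big)\le s.$$
The $m+1$ terms on the left have equal expectations, and the term with $i=0$ is $J(B_{j-1}\mid B_j)$. ∎

### 6.3 Proof of Theorem 3

Use the instance of Section 4 with $t=\sqrt k$. Let each cloud be $S_1+\dots+S_k$, where each $S_j$ consists of $m=\lfloor(n/3)^{1/k}\rfloor$ independent $\mathcal N(0,I/k)$ vectors. This satisfies the definition of a cloud.

Apply Lemma 11 with $q=o\pm aZ$ and $z=\pm Z/\sqrt k$. By submodularity,
$$\mathbb EJ(\{u^+,u^-\}\mid Q)\le\frac{2ks}{m+1}.$$
By Lemmas 8 and 10, the left side is at least $c_1-o(1)$. So $s=\Omega(n^{1/k})$. The streams used are simple, have length at most $2|U|=n^{O(1)}$, and end with at most $n$ points. ∎

### 6.4 Proof of Theorem 4

For the upper bound, apply the one-dimensional sketch of Section 5.3 to each coordinate of the embedding, using exact counters. A net argument gives $N_X(c)\le e^{O(d)}$, so the union bound over coordinates costs only a factor $\operatorname{poly}(d)$.

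For the lower bound, put $b=1/c'+\epsilon$, with $\epsilon>0$ small enough that
$$b':=\frac{b+2\epsilon}{1-\epsilon}+\epsilon<\frac{1-\epsilon}c.$$
Take $\epsilon$-nets $W$ and $W^*$ of the unit spheres of $X$ and its dual, each of size $e^{O(d)}$. Consider the zero-sum game in which the maximizer picks $\varphi\in W^*$, the minimizer picks $z\in W$, and the payoff is $\mathbf 1\{|\varphi(z)|>b\}$. Its value $p$ is positive, because $b<1-\epsilon$.

*The maximizer gives an embedding.* With positive probability, $O(d/p)$ samples $\varphi_i$ from the optimal strategy satisfy $\max_i|\varphi_i(z)|>b$ for every $z\in W$. Then
$$\|x\|_X/c'\le\max_i|\varphi_i(x)|\le\|x\|_X\quad\text{for all }x.$$
So $N_X(c')=O(d/p)$. Put $m=\lfloor\epsilon/p\rfloor$. If $m=0$, then $N_X(c')=O(d)$ and there is nothing to prove.

*The minimizer gives a hard instance.* Multiply the optimal strategy by a random sign. This gives a symmetric distribution on unit vectors with $\Pr[|\varphi(z)|>b]\le p$ for all $\varphi\in W^*$. Draw $z,S_1,\dots,S_k$ from it as in Lemma 11. Then
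$$\mathbb E\max_{y\in S_j}|\varphi(y)|\le b+mp\le b+\epsilon.$$

Take $k=O(d)$ sufficiently large, with $k\ge d/\epsilon$. By Hoeffding's inequality and a union bound, with probability at least $0.99$,
$$\sum_j\max_{y\in S_j}|\varphi(y)|\le k(b+2\epsilon)\quad\text{for all }\varphi\in W^*.$$
On this event, every vector of $S_1+\dots+S_k$ has norm at most $k(b+2\epsilon)/(1-\epsilon)$.

Let $\Delta=200kd$ and $\mathbb X=(\mathbb R/\Delta\mathbb Z)^d$. Let $\iota$ round down the representative in $[0,\Delta)^d$. For uniform $q$, put
$$Q=\iota(q+S_1+\dots+S_k),\qquad O=\{\iota(q+kz),\iota(q-kz)\}.$$
With probability at least $0.99$, no point wraps around the torus. Rounding moves each point by at most $d\le\epsilon k$ in the norm $X$. So with probability at least $0.98$, the sets $O$ and $Q$ are disjoint and
$$\operatorname{diam}O\ge2k(1-\epsilon)>2ckb'\ge c\operatorname{diam}Q.$$

Apply Lemma 11 to both $z$ and $-z$, and combine it with Lemma 10. This gives $s=\Omega(m/k)=\Omega(N_X(c')/d^2)$. ∎

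## 7. What remains open

Theorem 1 does not determine the exact exponents for MST, facility location or EMD. Its streams repeat points at intermediate times, and it does not apply to EMD in the plane.

For diameter on simple streams, Theorem 3 matches the upper bound as $c$ increases to $\sqrt3,\sqrt5,\sqrt7,\dots$, and asymptotically as $c\to\infty$. Between these values the exponent for simple streams remains open. As in [PSW26], our parameter $n$ counts surviving points. In terms of total stream length, we do not improve the exponent of [GH26].
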